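# The realization problem for integer alternating surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which double branched covers of non-split alternating links arise by integer surgery on a knot in $S^3$: Greene's changemaker condition is sufficient as well as necessary. This extends the solution of the lens space realization problem from two-bridge links to all non-split alternating links, and the proof uses no enumeration of lattices. For each base orbifold $S^2(a_1,\dots,a_n)$, it settles the integer realization problem for all but finitely many Seifert fibred spaces. We also prove the conjecture of Ni and Zhang that only finitely many slopes on hyperbolic knots produce Seifert fibred spaces over a given orbifold $S^2(a_1,a_2,a_3)$.

## 1. Introduction

The realization problem asks which 3-manifolds in a given class arise by surgery on a knot in $S^3$.

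A *changemaker* is a vector $\sigma=(\sigma_0,\dots,\sigma_r)\in\mathbb Z^{r+1}$ with
$$1=\sigma_0\le\dots\le\sigma_r,\qquad \sigma_k\le 1+\sigma_0+\dots+\sigma_{k-1}.$$
Equivalently, its entries are positive and nondecreasing, and every integer between $0$ and $\sum\sigma_i$ is the sum of a subset of them.

For a finite connected graph $G$, let $\Lambda(G)$ be the lattice of integer functions on the vertices, modulo constants, with norm
$$|x|^2=\sum_{\text{edges }uv}(x(u)-x(v))^2.$$
Its determinant is the number of spanning trees of $G$.

A connected alternating diagram has two dual Tait graphs $G$ and $G^*$. We label them so that the double branched cover, written $Y(G)$, bounds the 4-manifold of [OS1] with intersection form $-\Lambda(G)$. Then $Y(G^*)=-Y(G)$. For a reduced diagram neither graph has a bridge.

### Previous results

Greene [G2] proved that if $G$ has no bridge and $Y(G)$ is a positive integer surgery on a knot, then $\Lambda(G)\cong\sigma^\perp$ for a changemaker $\sigma$. He proved the converse for lens spaces [G1], by classifying the lattices that occur and matching them with Berge's knots.

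Other realization problems have been solved family by family. These include connected sums of lens spaces [G2], prism manifolds ([B+] and its sequels), the remaining spherical manifolds [Gu], and Nil manifolds [NZ].

For *non-integer* slopes, McCoy [M1, M2] solved the problem for all non-split alternating links, and Issa and McCoy [IM] solved it for most small Seifert spaces. McCoy's examples all come from unknotting crossings in alternating diagrams. Integer surgeries need not arise that way [BL, BKM], and to my knowledge the integer problem has remained open.

### New results

**Theorem A.** *Let $G$ be a connected plane graph without bridges. Then $Y(G)$ is obtained by positive integer surgery on a knot in $S^3$ if and only if $\Lambda(G)\cong\sigma^\perp$ for some changemaker $\sigma$.*

The new assertion is the "if" direction. The slope is $|\sigma|^2$.

Let $Y$ be a Seifert fibred rational homology sphere over $S^2(a_1,\dots,a_n)$, with $n\ge3$ and $2\le a_1\le\dots\le a_n$. With one of its orientations, $Y$ bounds a minimal negative definite star-shaped plumbing. Let $-b$ be the central weight. Then
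$$|H_1(Y)|=a_1\cdots a_n\Big(b-\sum\beta_i/a_i\Big),\qquad 0<\beta_i<a_i. \tag{1}$$
Theorem A applies to both orientations of $Y$ when $b\ge n$. This excludes only finitely many spaces over each base.

**Theorem B.** *Suppose that such a $Y$ is obtained by integer surgery on a knot in $S^3$.*

1. *If $n=3$, then $b\le a_3+4$.*
2. *If $b\ge n$, then $n\le4$.*

*Both bounds are attained.*

**Corollary C.** *If $p/q$-surgery on a hyperbolic knot in $S^3$ is Seifert fibred over $S^2(a_1,a_2,a_3)$, with $2\le a_1\le a_2\le a_3$, then $|q|\le 8$ and*
$$|p|<a_1a_2a_3(a_3+4).$$

The bound on $q$ is due to Lackenby and Meyerhoff [LM]. Corollary C proves the finiteness conjecture of Ni and Zhang [NZ]. They proved it for $S^2(2,3,6)$, and for $S^2(2,3,r)$ and $S^2(3,4,r)$ under an arithmetic hypothesis on $r$.

These results concern the manifolds and slopes. They do not classify the knots, so they do not settle the Berge conjecture or its Nil analogue in [NZ].

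### Method

Suppose $\Lambda(G)=\sigma^\perp$. We show that the coordinate function of the smallest entry of $\sigma$ is a sum of two edges of $G$ (§2), and that of the largest entry is a single edge (§3). The first fact yields a Floer simple knot in $Y(G)$ (§§4–5), which has a surgery to an L-space homology sphere $Z$. The second lets us prove $Z=S^3$ by induction (§6).

The standard vectors below are a variant of Greene's standard basis [G1]. Testing them against cuts at the first non-positive coordinate is a technique of McCoy [M1]; see also [BKM]. The use of Floer simple dual knots follows Hedden [H] and Rasmussen [R].

## 2. Changemaker graphs

Graphs may have loops and multiple edges. An edge $\varepsilon$ oriented from $u$ to $v$ defines the linear form $\varepsilon(x)=x(u)-x(v)$ on $\Lambda(G)$, and
$$x\cdot y=\sum_\varepsilon\varepsilon(x)\varepsilon(y).$$
Equations involving edges are equations of linear forms, but "distinct edges" refers to the underlying edges. A loop is the zero form. Any other edge maps onto $\mathbb Z$, with kernel $\Lambda(G/\varepsilon)$.

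The *support* of $x$ is the set of edges with $\varepsilon(x)\ne0$. Call $x$ *short* if $|\varepsilon(x)|\le1$ for every edge. A *bond* is a minimal nonempty cut, or equivalently a cut with both sides connected. A *bond vector* is the indicator function of one side of a bond.

**Lemma 2.1.**

1. *A vector $z$ is short if and only if $y\cdot(z-y)\le0$ for all $y\in\Lambda(G)$.*
2. *A short vector is a sum of bond vectors with disjoint supports.*
3. *An integral linear form $f$ is a sum of at most $n$ oriented edges, with repetition allowed, if and only if $f(z)\le n$ for all short $z$.*

*Proof.* (1) If $z$ is short, every term $\varepsilon(y)(\varepsilon(z)-\varepsilon(y))$ is non-positive. If $|\varepsilon(z)|\ge2$, take $y$ to be the indicator of a superlevel set of $z$ separating the ends of $\varepsilon$. Then $y\cdot(z-y)>0$.

(2) Write the vector as the sum of the indicators of its superlevel sets. Split each set into components, and then split the complement of each component into components.

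(3) This is linear programming duality for minimum cost flows with unit costs. The optima are integral because the incidence matrix is totally unimodular. ∎

A *changemaker graph* of rank $r$ is a connected graph $G$ with an identification
$$\Lambda(G)=L=\sigma^\perp\subset\mathbb Z^{r+1},$$
where $\sigma$ is a changemaker. Put $p=|\sigma|^2=\det L$. We write $e_i$ both for a basis vector of $\mathbb Z^{r+1}$ and for the form $x\mapsto x_i$ on $L$. The lattice $L$ has no vector of norm one, so $G$ has no bridge. Its vectors of norm two are the $e_i-e_j$ with $i\neq j$ and $\sigma_i=\sigma_j$.

A *standard vector of index $k\ge1$* is a vector
$$x=c_0e_0+c_1e_1+\dots+c_{k-1}e_{k-1}-e_k\in L,$$
with $c_0\in\{1,2\}$ and all other $c_i\in\{0,1\}$. One exists for each $k$, because $\sigma_k-1$ is a subset sum of the earlier entries. Forgetting $x_0$ identifies the group $L$ with $\mathbb Z^r$. Hence standard vectors of indices $1,\dots,k$ form a basis of
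$$L_k=\{x\in L: x_i=0\text{ for }i>k\}.$$

**Lemma 2.2.** *Standard vectors are short. If $z$ is short and $z_0,\dots,z_i\ge1$, then $z_i\le2$.*

*Proof.* Let $x$ be standard, and suppose $y\in L$ has $\sum y_j(x_j-y_j)>0$. Then $x_0=2$, $y_0=1$, and $y_j\in\{0,x_j\}$ for $j\ge1$. One of $y$ and $x-y$ is therefore nonzero with no negative coordinate. This is impossible in $\sigma^\perp$.

For the second claim, let $k>i$ be the first index with $z_k\le0$. Choose $A\subset\{0,\dots,k-1\}$ with $\sum_{j\in A}\sigma_j=\sigma_k-\sigma_i$, and put
$$y=e_i+\sum_{j\in A}e_j-e_k.$$
Suppose $z_i\ge3$. In $y\cdot(z-y)$, coordinate $i$ contributes at least $2$, coordinate $k$ at least $-1$, and every other coordinate at least $0$. This contradicts Lemma 2.1(1). ∎

By Lemmas 2.2 and 2.1(3), **the form $e_0$ is a sum of at most two oriented edges**. When $e_0=\varepsilon_1+\varepsilon_2$, let $\varepsilon_i$ run from $u_i$ to $v_i$. We call these vertices *terminals*.

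**Lemma 2.3.** *Suppose $\sigma_1=2$ and $e_0=\varepsilon_1+\varepsilon_2$. Then the support of $2e_0-e_1$ is a bond with five edges, including $\varepsilon_1$ and $\varepsilon_2$. At least seven of the ten ends of these edges are at terminals.*

*Proof.* The vector $y=2e_0-e_1$ is short and has norm five. If Lemma 2.1(2) split it into several bond vectors, one of them, say $x$, would satisfy $|x|^2=x\cdot y=2$. But a vector of norm two has $x_0=0$, so $|x\cdot y|\le1$. Thus $y$ is the indicator of one side $S$ of a bond. Since $y_0=2$, both $\varepsilon_i$ run from $S$ to $S^c$.

Let $z$ be the indicator of $\{u_1,u_2\}\cup(S^c\setminus\{v_1,v_2\})$. Then $z_0=2$, so $z_1\le2$ by Lemma 2.2. Hence $y\cdot z=2z_0-z_1\ge2$. Each edge of the bond contributes to $y\cdot z$ its number of terminal ends minus one. ∎

A *marking* is an expression $e_0=\varepsilon_1+\varepsilon_2$ with two distinct edges. After adding loops to $G$ if necessary, a marking always exists. The only case to check is $e_0=2\varepsilon\neq0$. Then $e_0$ takes only even values, so $\sigma_1=2$, and Lemma 2.3 supplies a second edge parallel to $\varepsilon$.

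Standard vectors are short and have $x_0\ge1$. Therefore
$$\varepsilon_1(x),\varepsilon_2(x)\in\{0,1\},\text{ not both zero, for every standard vector }x. \tag{2}$$

**Lemma 2.4 (reduction).** *Take a marking in which $\varepsilon_2$ is not a loop, and write $\varepsilon_2=-\sum_{i\ge1}\tau_ie_i$ on $L$. Then $G'=(G/\varepsilon_2)\setminus\varepsilon_1$ is connected, and*
$$\Lambda(G')=\tau^\perp\subset\mathbb Z^r.$$
*The $\tau_i$ are non-negative, and the nonzero ones, when sorted, form a changemaker. Contracting the bridges of $G'$ gives a changemaker graph for this vector.*

*Proof.* On $\ker\varepsilon_2$ we have $e_0=\varepsilon_1$. The quadratic form of $G'$ is thus
$$|x|^2-\varepsilon_1(x)^2=\sum_{i\ge1}x_i^2.$$
It is definite, so $G'$ is connected. Evaluating $\varepsilon_2$ on a standard vector $x$ of index $k$ gives
$$\tau_k=\varepsilon_2(x)+\sum_{0<i<k}c_i\tau_i. \tag{3}$$
By (2) and induction, $0\le\tau_k\le1+\sum_{0<i<k}\tau_i$. Hence the subset sums of $\tau$ fill an interval. Finally, the zero entries of $\tau$ correspond to the norm-one summands of $\Lambda(G')$, and so to the bridges. ∎

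## 3. The largest coordinate is an edge

**Proposition 3.1.** *In a changemaker graph of rank $r\ge1$, the form $e_r$ is an oriented edge.*

Equal entries of $\sigma$ may be reordered, so this applies to every coordinate with maximal entry.

*Proof.* Suppose first that all $\sigma_i=1$. If $z\in L$ has $z_r\ge2$, choose $j$ with $z_j<0$. Then $y=e_r-e_j$ has $y\cdot(z-y)>0$, so $z$ is not short. Lemma 2.1(3) gives the result.

We now use induction on $r$. Assume that $\sigma_r\ge2$ and that $e_r$ is not an edge. Fix a marking.

**Step 1: neither marked edge vanishes on $L_{r-1}$.** If $k$ is the first index with $\sigma_k\ge2$, there is a standard vector of index $k$ with $c_0=2$. Hence neither marked edge is a loop. A non-loop edge vanishing on $L_{r-1}=\ker e_r$ would equal $\pm e_r$.

**Step 2: $\tau_r$ is a maximal entry of $\tau$ in Lemma 2.4.** Suppose that $\sigma_j<\sigma_k$ are consecutive distinct values, with $j\ge1$. Reordering equal entries, assume $j=k-1$. Since
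$$0\le\sigma_k-\sigma_{k-1}-1\le\sigma_0+\dots+\sigma_{k-2},$$
some standard vector of index $k$ has $c_{k-1}=1$. By (3), $\tau_k\ge\tau_j$.

It remains to treat ties $\sigma_j=\sigma_r$. If $\tau_j\ne\tau_r$, then $d=e_j-e_r$ has $\varepsilon_1(d)=-\varepsilon_2(d)\ne0$. Its support is then exactly $\{\varepsilon_1,\varepsilon_2\}$. If $\sigma_1=2$, this contradicts minimality of the bond in Lemma 2.3. If $\sigma_1=1$, the support of $e_0-e_1$ contains exactly one marked edge, so $d\cdot(e_0-e_1)=\pm1$. But these vectors have no coordinate in common.

**Step 3: each marked edge has a companion.** Steps 1 and 2 let us apply the induction hypothesis to the graph of Lemma 2.4. We obtain an unmarked edge $\chi$ that equals $e_r$ on $\ker\varepsilon_2$. Thus $e_r=\chi+t\varepsilon_2$ for some integer $t\ne0$.

Some standard vector $x\in L_{r-1}$ has $\varepsilon_2(x)=1$, so $t=-\chi(x)=\pm1$. The same argument applies to $\varepsilon_1$. Hence there are unmarked oriented edges
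$$\psi_i=\varepsilon_i+s_ie_r,\qquad s_i=\pm1,\quad i=1,2.$$
Since $e_r$ is not an edge, some short $z$ has $|z_r|\ge2$. Necessarily $|z_r|=2$.

**Step 4: the case $s_1=s_2$.** Replacing $z$ by $-z$ if necessary, we have $\varepsilon_i(z)=1$ and $\psi_i(z)=-1$ for both $i$. In particular $z_0=2$. Let $k$ be the first index with $z_k\le0$, and let $x$ be standard of index $k$. Computing in coordinates gives
$$x\cdot(z-x)\ge-1-z_k.$$
If $k=r$, the right side is $1$, contradicting shortness of $z$.

If $k<r$, the right side is at least $-1$. By (2), some $\psi_i(x)=\varepsilon_i(x)=1$. When $x\cdot(z-x)$ is computed over edges, this $\psi_i$ contributes $-2$ and every other edge contributes at most $0$. This is again a contradiction.

**Step 5: the case $s_1=-s_2$.** Say $s_1=1$. The edges $\psi_1,\psi_2$ are distinct. Indeed, $\psi_1=-\psi_2$ would give $e_0=0$, and $\psi_1=\psi_2$ would give $|(\varepsilon_2-\varepsilon_1)(z)|=4$.

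Put $f=\varepsilon_1-\psi_2$. Expanding gives
$$\varepsilon_1^2+\varepsilon_2^2+\psi_1^2+\psi_2^2=e_0^2+e_r^2+f^2.$$
Let $R$ be the set of edges other than these four. Then
$$\sum_{0<i<r}e_i^2=f^2+\sum_{\varepsilon\in R}\varepsilon^2.$$
Compare coefficients in the free variables $e_1,\dots,e_r$. Each form on the right is zero or $\pm e_i$ with $0<i<r$, and each such $i$ occurs exactly once.

Contract all edges of $R$. The resulting graph has four edges. Its lattice is $(1,\sigma_r)^\perp$ if $f=0$, and $(1,\sigma_j,\sigma_r)^\perp$ if $f=\pm e_j$. These have determinants at least $5$ and $6$, respectively. But a four-edge graph has at most $4$ spanning trees if it has two vertices, and at most $5$ if it has three. This contradiction completes the proof. ∎

**Corollary 3.2.** *If $\sigma_r\ge2$, then for any marking, $e_r$ is an unmarked edge.*

*Proof.* Otherwise, say $\varepsilon_2=\pm e_r$, and no unmarked edge is parallel to it. The graph of Lemma 2.4 then has lattice $\mathbb Z^{r-1}$, so it is a tree with loops. Hence $G$ has at most $r+1$ non-loop edges. As it has $r+1$ vertices and no bridge, it is a cycle with loops. Thus $p=r+1$, contradicting $\sigma_r\ge2$. ∎

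## 4. Cycles through the marked edges

Let $G\subset S^2$ be a plane graph with two distinct oriented edges $\varepsilon_1,\varepsilon_2$. Choose small discs $B_1,B_2$ around their midpoints. Identify the complementary annulus with $(\mathbb R/2\mathbb Z)\times[0,1]$, so that $\varepsilon_i$ enters $B_i$ at angle $0$ and leaves at angle $1$.

A simple cycle through both edges meets the annulus in two disjoint spanning arcs. Relative to the boundary, they are isotopic to the arcs
$$t\mapsto(j+wt,t),\qquad j=0,1,$$
for a unique integer $w$. Call $w$ the *winding* of the cycle. It is odd exactly when the two edges are coherently oriented along the cycle.

Orient both arcs from $B_1$ to $B_2$. Up to a fixed sign and additive constant, $w$ is their algebraic intersection number with a fixed spanning arc whose ends are off $G$.

Call the pair of edges *tame* if all windings lie in a set of two consecutive integers. The pair is tame if either edge is a loop or if they share a vertex, since then at most one winding occurs. Contracting other edges that are bridges does not affect tameness.

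**Proposition 4.1.** *Every marking of a plane changemaker graph is tame.*

*Proof.* We use induction on $r$. For $r=0$ all edges are loops.

**Case $\sigma_1=2$.** A simple closed curve crosses each of the five edges of Lemma 2.3 once and otherwise misses $G$. We may assume it passes through $B_1$ and $B_2$. One of its two arcs in the annulus, $\gamma$, crosses at most one edge. Every cycle through both marked edges therefore has intersection number $-1$, $0$ or $1$ with $\gamma$.

Suppose that both $1$ and $-1$ occur, for cycles $C$ and $C'$. Both cycles use the edge $\psi$ crossing $\gamma$. By parity each uses exactly one more edge of the bond, say $\theta$ for $C$ and $\theta'$ for $C'$. These cross the other arc of the curve.

On each side of the bond, a cycle joins its four bond edges in pairs by disjoint paths. Planarity forbids pairing $\varepsilon_1$ with $\varepsilon_2$, and the pairings on the two sides must differ. Since the intersection numbers are opposite, after possibly exchanging $C$ and $C'$ the pairings are as follows.

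| | in $S$ | in $S^c$ |
|---|---|---|
| $C$ | $\{\varepsilon_1,\psi\},\ \{\varepsilon_2,\theta\}$ | $\{\varepsilon_2,\psi\},\ \{\varepsilon_1,\theta\}$ |
| $C'$ | $\{\varepsilon_2,\psi\},\ \{\varepsilon_1,\theta'\}$ | $\{\varepsilon_1,\psi\},\ \{\varepsilon_2,\theta'\}$ |

An end that is paired with one marked edge cannot lie at a vertex of the other, because the paths are disjoint. Thus $\psi$ has no terminal end. If $\theta=\theta'$, that edge has none either.

If $\theta\ne\theta'$, suppose the order along the curve is $\varepsilon_2,\theta,\theta',\varepsilon_1$. In the disc containing $S^c$, the path of $C$ from $\theta$ to $\varepsilon_1$ avoids $v_2$ and separates $\theta'$ from $\varepsilon_2$. So $\theta'$ does not end at $v_2$. By the table it does not end at $v_1$ either. Symmetrically, the end of $\theta$ in $S^c$ is not a terminal. For the opposite order, the same argument applies in $S$.

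In every case at least four of the ten ends are not terminals. This contradicts Lemma 2.3.

**Case $\sigma_1=1$.** The support of $e_0-e_1$ consists of one marked edge, say $\varepsilon_2$, and one unmarked edge $\eta$. Orient $\eta$ so that $\eta(e_0-e_1)=1$. Then $e_0-e_1=\varepsilon_2+\eta$ as forms, so $e_1=\varepsilon_1-\eta$.

Every cycle through $\varepsilon_2$ contains $\eta$. It therefore suffices to prove tameness in $G/\eta$, and we may assume that the four terminals are distinct there.

Apply Lemma 2.4 to $e_1=\varepsilon_1-\eta$, with the indices $0$ and $1$ exchanged. Up to bridges, $G'=(G/\eta)\setminus\varepsilon_1$ is a changemaker graph of smaller rank, in which the coordinate $e_0$ has entry $\eta(e_0-e_1)=1$. Hence the form
$$e_0(x)=x(u_1)+x(u_2)-x(v_1)-x(v_2)$$
is a sum of two edges of $G'$, and by induction every such pair is tame. There are two possibilities.

*(a) $G'$ has an edge $\varepsilon_1'$ from $u_1$ to $v_1$.* The edges $\varepsilon_1,\varepsilon_1'$ bound a disc not containing $\varepsilon_2$. No simple path from $u_1$ to $v_1$ through $\varepsilon_2$ enters its interior. Sliding $\varepsilon_1$ across this disc shows that tameness of $(\varepsilon_1',\varepsilon_2)$ implies tameness of $(\varepsilon_1,\varepsilon_2)$.

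*(b) $G'$ has edges $u_1v_2$ and $u_2v_1$.* Together with the marked edges they form a quadrilateral $Q$. A cycle through both marked edges consists of those edges and two disjoint paths. Each path lies in one of the closed discs bounded by $Q$.

If the paths join adjacent corners, the cycle has the same winding as $Q$. Otherwise they join $u_1$ to $u_2$ and $v_1$ to $v_2$, in opposite discs. The winding then differs from that of $Q$ by $\pm1$, according to which disc contains the first path.

So tameness fails exactly when both arrangements of diagonal paths occur. The same criterion applies to the other two sides of $Q$, and those form a tame pair. ∎

## 5. A Floer simple knot

### A model for $Y(G)$

View $G\subset S^2\subset S^3$. Let $N$ be a thin regular neighbourhood of $G$, let $M$ be its exterior, and let $m_\varepsilon\subset\partial M$ be a meridian of the edge $\varepsilon$.

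Form a Kirby diagram as follows. For each face but one, take a dotted circle in that face, parallel to its boundary and contained in $N$. Add a $(-1)$-framed 2-handle along every $m_\varepsilon$. This describes the manifold $X(G)$ of [OS1, §3]; see also [OS2, p. 719]. It has boundary $Y(G)$, trivial $H_1$, and intersection form $-\Lambda(G)$.

Zero-surgery on the dotted circles gives the double $M\cup\overline M$. So $Y(G)$ is obtained from this double by $(-1)$-surgery on all the $m_\varepsilon$, relative to the framing from $\partial M$. In particular, the omitted face is irrelevant. Changing one surgery has the following effect.

- Omitting the surgery on $m_\chi$, for a non-loop $\chi$, gives $Y(G/\chi)$. This is because $N$ is also a regular neighbourhood of $G/\chi$.
- Changing its coefficient to $0$, for a non-bridge $\chi$, gives $Y(G\setminus\chi)$. This is because the surgery attaches a 2-handle along $m_\chi$ to both $M$ and $\overline M$.

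Both statements also hold for the pair $(Y(G),K)$, for any knot $K$ in the interior of $M$.

### The knot

Fix two distinct oriented edges, called marked. A knot $K\subset M$ is *admissible* if the following hold.

1. It projects to a simple closed curve in $S^2$. Possibly after reflection in $S^2$, it lies above $S^2$ except for one small dip under each marked edge. At these two crossings the marked edges leave the same side of the curve.
2. For each cycle $C$ through both marked edges, either $C\cup K$ is an unlink, or $K$ is isotopic in $S^3\setminus C$ to the curve of slope $+2$ on $\partial N(C)$.

Admissibility persists when we delete an unmarked non-bridge or contract an unmarked non-loop. Indeed, each cycle of the new graph is isotopic in the complement of $K$ to a cycle of the old one.

**Lemma 5.1.** *A tame pair of edges has an admissible knot.*

*Proof.* Choose consecutive integers $w_0,w_1$, with $w_0$ even, that include all windings. Join the two arcs $t\mapsto(\pm\frac12+w_0t,t)$ by a chord in each $B_i$ crossing $\varepsilon_i$ once. Lift this curve above $S^2$, except at those two crossings. The result satisfies (1), because $w_0$ is even.

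Any isotopy of a cycle within the annulus avoids $K$. A cycle of winding $w_0$ can thus be straightened to cross $K$ only in the $B_i$, where it passes over $K$. It forms an unlink with $K$.

All cycles of winding $w_1$ can be straightened to one and the same curve. This curve and $K$ form a four-crossing diagram with linking number $\pm2$, so they form the torus link $T(2,\pm4)$. Thus $K$ is the curve of slope $\pm2$ around the cycle. Reflecting $K$ in $S^2$ changes the sign, so one of the two choices satisfies (2). ∎

All Floer homology is taken over $\mathbb F_2$.

**Proposition 5.2.** *If $K$ is admissible, then $\dim\widehat{HFK}(Y(G),K)$ is at most the number of spanning trees of $G$.*

*Proof.* We use induction on the number of edges, following the deletion–contraction argument of [OS1]. Let $\chi$ be an unmarked edge.

Suppose $\chi$ is neither a loop nor a bridge. The surgery exact triangle for $m_\chi$ in the sutured complement of $K$ [GW, §4] gives
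$$\dim\widehat{HFK}(Y(G),K)\le\dim\widehat{HFK}(Y(G/\chi),K)+\dim\widehat{HFK}(Y(G\setminus\chi),K).$$
The numbers of spanning trees satisfy the corresponding equality.

Suppose $\chi$ is a bridge. Then $m_\chi$ bounds a disc in $\overline M$, which misses $K$ and the other surgery curves. Its surgery has no effect on the pair, so we may contract $\chi$.

Suppose $\chi$ is a loop. Then a longitude of $\chi$ bounds a disc in $M$ on the side of $S^2$ away from $K$, deep enough to miss the two dips. The double of this disc is a sphere that meets $m_\chi$ once and misses $K$ and the other surgery curves. All integer surgeries on $m_\chi$ therefore give the same pair, so we may delete $\chi$.

We are left with a graph having only the two marked edges. If they form a cycle $C$, blowing down the two meridians presents $Y(G)$ as $+2$-surgery on $C$. By (2), $K$ bounds a disc there, so the dimension is $2$.

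Otherwise each edge is a loop or a bridge. Omit the face that is not a monogon and blow down the meridians. This presents $Y(G)$ as $+1$-surgery on parallel copies of the loops. These bound disjoint discs on the side of $S^2$ containing the dips, and each disc meets $K$ once. So they are meridians of the unknot $K$. Hence $K$ is an unknot in $Y(G)=S^3$, and the dimension is $1$. ∎

## 6. Proof of Theorem A

We use four known facts.

**(F1)** [OS1, Proposition 3.3 and Theorem 3.4] The manifold $Y(G)$ is an L-space. Restriction from $X(G)$ identifies its $\mathrm{Spin}^c$ structures with the characteristic covectors of $\Lambda(G)$ modulo $2\Lambda(G)$. Moreover,
$$4d(Y(G),\mathfrak t)=\operatorname{rank}\Lambda(G)-\min_{\xi\in\mathfrak t}|\xi|^2.$$

**(F2)** [NW] Let $Y$ be an L-space, and let $K$ generate $H_1(Y)\cong\mathbb Z/p$. Suppose $\dim\widehat{HFK}(Y,K)=p$, and let $g$ be the minimal genus of a rational Seifert surface. Then for some $\mathfrak t$,
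$$|d(Y,\mathfrak t+\mathrm{PD}[K])-d(Y,\mathfrak t)|=1+\frac{2g-1}{p}.$$
This is the equality case of the Ni–Wu genus bound. It follows by applying the symmetry of [NW, §3] to a generator of extreme Alexander grading.

**(F3)** [OS3] Let $Y$ be $p$-surgery on a genus $g$ knot in a homology sphere $Z$, where $p>0$ and $p\ge2g$. Suppose $\mathfrak t$ extends over the surgery cobordism with $c_1$ evaluating to $t\in\{0,\pm1\}$ on a generator of $H_2$. Then
$$\widehat{HF}(Y,\mathfrak t)\cong\widehat{HF}(Z),\qquad d(Y,\mathfrak t)=d(Z)+\frac{t^2/p-1}{4}.$$
This is the large surgery formula at $s=\lfloor p/2\rfloor\ge g$.

**(F4)** [OS4]; see [G2, §2]. If $\pm1$-surgery on $J\subset S^3$ is an L-space with $d=0$, then $J$ is the unknot.

Necessity in Theorem A is Greene's changemaker theorem [G1, G2]. For sufficiency, let $G$ be a plane changemaker graph. Adding loops changes neither $\Lambda(G)$ nor $Y(G)$, so we may choose a marking. Proposition 4.1 and Lemma 5.1 then provide an admissible knot $K$.

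Let $Z(G,K)$ be the result of surgery on $K\subset Y=Y(G)$, with framing $+1$ in the Kirby diagram. We will show that $Z(G,K)=S^3$.

**Lemma 6.1.** *The manifold $Z=Z(G,K)$ is a homology sphere, and $Y$ is $+p$-surgery on the dual knot. Moreover, $Z$ is an L-space with $d(Z)=0$. If all $\sigma_i=1$, the dual knot is trivial.*

*Proof.* **The intersection form.** Let $W$ be the surgery cobordism from $Y$ to $Z$. For $x\in L$, let $\delta x\in\mathbb Z^E$ be its vector of edge values. Let $\hat\varepsilon\in\mathbb Z^E$ be the indicator of the two marked edges.

Suitably oriented, $K$ has the same linking numbers with the dotted circles as $m_{\varepsilon_1}+m_{\varepsilon_2}$. It has linking number zero with every $m_\varepsilon$. So $H_2(X(G)\cup W)$ consists of the handle combinations
$$(\delta x-t\hat\varepsilon,\ t),\qquad x\in L,\quad t\in\mathbb Z.$$
The negative of the self-intersection of this class is
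$$|\delta x-t\hat\varepsilon|^2-t^2=|x|^2-2tx_0+t^2=|x-te_0|^2.$$
Since $\sigma_0=1$, we have $L+\mathbb Ze_0=\mathbb Z^{r+1}$. The intersection form is therefore $-\mathbb Z^{r+1}$, and $H_2(W)$ is generated by $\sigma$. It follows that $Z$ is a homology sphere and that the dual surgery coefficient is $+p$.

**The correction terms.** Every characteristic covector of $L$ is the orthogonal projection $\bar c$ of a vector $c\in\mathbb Z^{r+1}$ with odd entries, and
$$|\bar c|^2=|c|^2-(c\cdot\sigma)^2/p.$$
Its $\mathrm{Spin}^c$ structure is determined by $c\cdot\sigma$ modulo $2p$. The class $e_0$ runs once over the handle attached along $K$. Thus increasing $c\cdot\sigma$ by $2$ adds $h=\pm\mathrm{PD}[K]$.

Given $\mathfrak t$, choose $c$ so that $\bar c$ has minimal norm in $\mathfrak t$. Adding a multiple of $2\sigma$, assume $0\le c\cdot\sigma<2p$. Write $c=2\alpha+(1,\dots,1)$.

For each $j\ge0$ choose $A_j\subset\{0,\dots,j-1\}$ with $\sum_{i\in A_j}\sigma_i=\sigma_j-1$, and put
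$$y_j=e_j-\sum_{i\in A_j}e_i,\qquad\text{so that }y_j\cdot\sigma=1.$$
If $\alpha\cdot y_j\ge1$ for every $j$, then induction gives $\alpha_j\ge\sigma_j$ for every $j$. This would force $c\cdot\sigma>2p$. So some $j$ has $\alpha\cdot y_j\le0$. For $c'=c+2y_j$ we get
$$|c'|^2-|c|^2=8(\alpha\cdot y_j+1)\le8,$$
and hence $|\bar c'|^2-|\bar c|^2\le8-4/p$. By (F1),
$$d(Y,\mathfrak t)-d(Y,\mathfrak t+h)\le2-1/p.$$
This holds for every $\mathfrak t$. By conjugation symmetry it also holds in absolute value.

**The genus.** Proposition 5.2 gives $\dim\widehat{HFK}(Y,K)\le p$, and the reverse inequality always holds. So (F2) applies, and the genus $g$ of the dual knot satisfies $2g\le p$.

By the changemaker property there is $c\in\{\pm1\}^{r+1}$ with $t=c\cdot\sigma\in\{0,1\}$. The projection of any $\{\pm1\}$-vector has minimal norm in its class, since adding an element of $2L$ preserves both $c\cdot\sigma$ and the oddness of the entries. The corresponding correction term of $Y$ is thus $(t^2/p-1)/4$. Now (F3) shows that $Z$ is an L-space with $d(Z)=0$.

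Finally, suppose all $\sigma_i=1$. Every $\mathfrak t$ is represented by a $\{\pm1\}$-vector $c$ with $-p\le c\cdot\sigma<p$. Changing one entry from $-1$ to $1$ gives
$$|d(Y,\mathfrak t+h)-d(Y,\mathfrak t)|=|c\cdot\sigma+1|/p<1.$$
By (F2), $g=0$. ∎

**Completion of the proof.** We show by induction on $r$ that $Z(G,K)=S^3$ for every marked plane changemaker graph and every admissible $K$.

Suppose first that all $\sigma_i=1$. Apart from loops, $G$ is a point or a cycle. This is clear for $r\le1$. For $r\ge2$, Proposition 3.1 shows that $e_0,\dots,e_r$ are distinct edges. They account for the whole quadratic form, so the bridgeless graph $G$ has $r+1$ vertices and $r+1$ non-loop edges. Thus $Y$ is $S^3$ or a lens space. By Lemma 6.1 the homology sphere $Z$ is a connected summand of $Y$, so $Z=S^3$.

Now suppose $\sigma_r\ge2$. By Corollary 3.2 there is an unmarked edge $\chi=e_r$. Then $G/\chi$ is a plane changemaker graph for $(\sigma_0,\dots,\sigma_{r-1})$. It has the same marking, and $K$ remains admissible. By induction $Z(G/\chi,K)=S^3$.

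The manifold $Z(G,K)$ is obtained from this sphere by integer surgery on the knot $m_\chi$. By Lemma 6.1 it is an L-space homology sphere with $d=0$. So the coefficient is $\pm1$, and (F4) shows that $m_\chi$ is unknotted. Hence $Z(G,K)=S^3$.

By Lemma 6.1, $Y(G)$ is $p$-surgery on a knot in $S^3$. ∎

## 7. Seifert fibred surgeries

Let $Y$ be as in Theorem B, with $b\ge n$. Start with its plumbing tree, with central vertex $o$. Add a vertex $\rho$, joined to each vertex of the tree by enough edges to make the degree equal to the absolute value of the weight. Call the resulting plane graph $G$. Blowing down the meridians in the diagram of §5 for $G^*$ gives the plumbing with reversed orientation. So the two orientations of $Y$ are $Y(G)$ and $Y(G^*)$.

Put $k=b-n$. The two graphs have the following form.

- The graph $G$ consists of $k$ edges and $n$ pieces, one for each leg, in parallel between $o$ and $\rho$. Identifying $o$ with $\rho$ turns piece $i$ into a loopless graph $H_i$ with $a_i$ spanning trees.
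- The graph $G^*$ is a ring of $k$ edges and $n$ pieces $H_i^*$ in series. Each $H_i^*$ is bridgeless and has $a_i$ spanning trees.

If $Y$ is an integer surgery, then $G$ or $G^*$ is a changemaker graph.

**Lemma 7.1.** *Let $\Gamma\subset\mathbb Z^J$ be a lattice, with $0\in J$. Suppose it is spanned by vectors $x$ with the following two properties: $|x_i|\le1$ for $i\ne0$; and the only $y\in\Gamma$ with $y_0=0$ and all $y_i\in\{0,x_i\}$ is zero. Then $e_0$ is nonzero on every nonzero orthogonal summand of $\Gamma$.*

*Proof.* Let $y$ be the component of such an $x$ in a summand on which $e_0$ vanishes. Then
$$0=y\cdot(x-y)=\sum_{i\ne0}y_i(x_i-y_i).$$
Every term is non-positive, so $y_i\in\{0,x_i\}$ for all $i$. Thus $y=0$. ∎

The standard vectors of $\sigma^\perp$ satisfy this hypothesis. If $y\neq0$ were as in the lemma, one of $y$ and $x-y$ would be nonzero with no negative coordinate.

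**Lemma 7.2.** *If each block of a changemaker graph of rank $r$ has at most $a$ spanning trees, where $a\ge1$, then $r\le a-1$.*

*Proof.* We ignore loops and use induction on $r$. If there is at most one block, then $r+1\le p\le a$.

Otherwise choose a marking. By Lemma 7.1 every block contains a marked edge, so there are exactly two blocks, with one marked edge in each. A two-edge cut containing a marked edge gives a vector $\pm(e_0-e_i)$ supported in its block. No two such vectors are orthogonal. Hence some marked edge, say $\varepsilon_1$, lies in no two-edge cut.

The graph $(G/\varepsilon_2)\setminus\varepsilon_1$ is therefore bridgeless. By Lemma 2.4 it is a changemaker graph of rank $r-1$. Each of its blocks has at most $a-1$ spanning trees, so $r-1\le a-2$. ∎

### Proof of Theorem B(1)

We may assume $b\ge3$.

**Suppose $G$ is a changemaker graph.** Choose one standard vector of each index. Let $x$, of index $j$, be the first with $x(o)\ne x(\rho)$. There are $b$ edge-disjoint paths from $o$ to $\rho$, so
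$$b\le|x|^2\le j+4.$$
By repeated use of Proposition 3.1, $L_{j-1}$ is the lattice of a contraction of $G$. By the choice of $j$, this contraction identifies $o$ and $\rho$. Its blocks thus have at most $a_3$ spanning trees each. Lemma 7.2 gives $j\le a_3$, so $b\le a_3+4$.

**Suppose $G^*$ is a changemaker graph**, with lattice $L=\sigma^\perp$. Assume for a contradiction that $k\ge a_3+2$. Orient the single edges $\eta_1,\dots,\eta_k$ coherently around the ring. A vector of $L$ is specified by its values on the $\eta_i$ and its restriction to
$$\Gamma=\Lambda(H_1^*)\oplus\Lambda(H_2^*)\oplus\Lambda(H_3^*).$$
The only constraint is that the total change around the ring is zero. Hence $L$ is spanned by two kinds of vectors.

- The vectors $d_i$ with $\eta_i(d_i)=1$, $\eta_{i+1}(d_i)=-1$, and all other edge values zero.
- Bond vectors of a single piece, extended using only $\eta_1$. A bond has at most as many edges as its graph has spanning trees, so these vectors have norm at most $a_3+1$.

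The $d_i$ have norm two and form a chain of type $A_{k-1}$. After reversing the ring if necessary, $d_i=e_{\pi(i)}-e_{\pi(i+1)}$, for distinct indices $\pi(1),\dots,\pi(k)$ with a common entry $s$ in $\sigma$. Pairing with $d_i$ shows that the form $F=e_{\pi(i)}-\eta_i$ is independent of $i$. It vanishes on the $d_i$.

Suppose $F(x)\ne0$ for a vector $x$ of the second kind. Then $x$ has $k-1$ equal nonzero coordinates, and at least one more of the opposite sign. So $|x|^2\ge k>a_3+1$, which is impossible. Therefore $\eta_i=e_{\pi(i)}$ for every $i$.

Let $J$ be the set of indices other than the $\pi(i)$. Subtracting $\sum\eta_i^2$ from the norm identifies
$$\Gamma=\Big\{\xi\in\mathbb Z^J:\ \sum_{j\in J}\sigma_j\xi_j\equiv0\pmod s\Big\}.$$
As $\Gamma$ has no vector of norm one, $s$ divides no $\sigma_j$ with $j\in J$. In particular $s>1$ and $0\in J$.

Call $\sum\sigma_j\xi_j$ the *weight* of $\xi$. Every integer in $[1,s]$ is the weight of a vector $e_0+\sum_{i\in A}e_i$, where all indices in $A$ have $\sigma_i<s$. Consider the following vectors of $\Gamma$:

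- a standard vector of index $j$, for each $j\ge1$ with $\sigma_j<s$;
- a vector $e_0+\sum_{i\in A}e_i-e_j$ whose positive part has weight $\sigma_j\bmod s$, for each $j\in J$ with $\sigma_j>s$;
- one vector $e_0+\sum_{i\in A}e_i$ of weight $s$.

They span $\Gamma$. Indeed, the first two kinds reduce any element to a multiple of $se_0$, and they reduce the last vector to $se_0$.

They also satisfy the hypothesis of Lemma 7.1. For a nonzero $y$ as in that lemma, one of $y$ and $x-y$ would have weight strictly between $0$ and $s$. Hence $e_0$ is nonzero on all three summands of $\Gamma$.

On the other hand, $e_0=\varepsilon_1+\varepsilon_2$ vanishes on every $d_i$. Since $k\ge3$, neither marked edge is one of the $\eta_i$. Some piece contains no marked edge, and $e_0$ vanishes on its summand. This contradiction shows that $k\le a_3+1$, that is, $b\le a_3+4$. ∎

### Proof of Theorem B(2)

Let $G'$ be whichever of $G$ and $G^*$ is a changemaker graph, and choose a marking. At least $n-2$ pieces contain no marked edge. Reordering the pieces and single edges changes neither the manifold, the lattice, nor the edge forms. So we may assume that $n-2$ unmarked pieces are consecutive. Their union $G_0$ is cut off by a disc in $S^2$ whose boundary meets $G'$ in two vertices.

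Choose an admissible knot $K$, and thicken the disc to a flat ball $B$ missing $K$. Let $P\subset Y(G')$ consist of the two copies of $M\cap B$, with the surgeries belonging to $G_0$. Its boundary is the double of an annulus, hence a torus. By §6, $Y(G')\setminus K$ embeds in $S^3$. Thus $P$ is the exterior of a possibly trivial knot in $S^3$.

If we erase the rest of the graph, or replace it by an arc carrying no surgery, the complement of $P$ becomes a solid torus. So $P$ has Dehn fillings $Y(G_0)$ and $Y(G_1)$, where $G_1$ is $G_0$ with its two boundary vertices identified.

One of these two graphs is an iterated one-point union of $n-2$ of the $H_i$ or of the $H_i^*$. The corresponding filling is a connected sum of $n-2$ lens spaces. Greene [G2] proved that a connected sum of lens spaces obtained by surgery on a knot has at most two summands. Hence $n\le4$. ∎

### Sharpness

Let $l,m\ge2$ be coprime, and let $t\ge\max(l,m)$. Surgery of slope $lm(t+1)^2+t$ on the $(lm(t+1)+1,\,t+1)$-cable of $T(l,m)$ is Seifert fibred over $S^2(l,m,t)$ [Go, Mo]. The two fibres of the torus knot exterior contribute $1\pm1/(lm)$ to $\sum\beta_i/a_i$. So (1) gives $b>t+3$, and therefore $b=t+4$. For $(l,m,t)=(2,3,6)$ this is the Nil slope $300$ of [NZ].

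For part (2), take $\sigma=(1,1,2,5,5,10)$. The vectors
$$e_3-e_0-2e_2,\quad e_0-e_1,\quad e_2-e_0-e_1,\quad e_4-e_3,\quad e_5-e_4-e_3$$
form a star with central norm $6$ and leaves of norms $2,3,2,3$. Their Gram determinant is $156=|\sigma|^2$, so they are a basis of $\sigma^\perp$. By Theorem A, the corresponding Seifert space with four exceptional fibres is $156$-surgery on a knot.

### Proof of Corollary C

We may take $q>0$, and $q\le8$ by [LM]. The bound on $p$ is trivial when $p=0$. It follows from (1) when $b\le2$, and from (1) and Theorem B(1) when $q=1$.

Suppose that $q\ge2$ and $b\ge3$. Issa and McCoy [IM, Theorem 1.4] proved that the manifold is then also $p/q$-surgery on a torus knot $T(l,m)$ or on a cable of one. Its exceptional fibres have orders $|l|$, $|m|$ and some $t\ge2$.

For the torus knot, $t=|p-lmq|$ by [Mo]. Thus $|p|\le8|lm|+t$.

For a cable with winding number $w$, we have $p\equiv\pm1\pmod{wq}$, and the manifold is $p/(w^2q)$-surgery on $T(l,m)$ [Go]. Hence $t=|p-lmw^2q|\equiv\pm1\pmod{wq}$, which gives $wq\le t+1$. Therefore
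$$|p|\le|lm|w^2q+t\le\tfrac12|lm|(t+1)^2+t.$$

In both cases $|p|<|lm|\,t\,(t+4)\le a_1a_2a_3(a_3+4)$. ∎
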